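\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{fait}[thm]{Fact}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\monster}{\mathcal U}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\eq}{\mathrm{eq}}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\acl}{acl}
\DeclareMathOperator{\dcl}{dcl}
\DeclareMathOperator{\Aut}{Aut}

\title{Homogeneous NIP structures: finite bounds and strongly minimal sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be an NIP structure which is homogeneous in a finite relational language. We prove that $M$ is finitely bounded and that its theory is axiomatised by one sentence and finitely many schemes of infinity. In particular, there are only countably many such structures.

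We also prove that the theory of $M$ is finitely axiomatisable if and only if it is distal, if and only if no strongly minimal set is definable in $M^{\eq}$. This establishes the two axiomatisability statements in Simon's conjecture on homogeneous NIP structures.
\end{abstract}
\maketitle

A countably infinite structure is \emph{finitely homogeneous} if its language is finite and relational and every isomorphism between finite substructures extends to an automorphism. Such a structure is NIP exactly when the number of types over a finite set is polynomially bounded, and it then has finite dp-rank. Dense linear orders, equivalence relations, dense trees and ultrametric spaces give examples.

In \cite{invdp}, Simon looks for definable pieces of types and describes dp-rank in dp-minimal theories. That description is simplest for distal theories, which in rank one are those with no non-realised generically stable type. The paper ends by asking what remains of it in finite rank. For finitely homogeneous NIP structures $M$, Simon later made a precise conjecture \cite{rank1}. It has four parts:
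\begin{enumerate}
\item $\Aut(M)$ acts oligomorphically on $S_1(M)$;
\item $M$ is interpretable in a distal finitely homogeneous structure;
\item up to bi-interpretability, the theory of $M$ is quasi-finitely axiomatisable;
\item if $M$ is not distal, then its theory is not finitely axiomatisable.
\end{enumerate}
Either of (2) and (3) implies that there are only countably many such $M$. Without NIP there are continuum many \cite{Henson}.

We prove (3) and (4). The first step is a statement about types over finite sets.

\begin{thm}\label{th_local}
Let $M$ be finitely homogeneous and NIP, and let $x$ be a finite tuple of variables. There is $k$ with the following property. Let $A\subset M$ be finite and let $p(x)$ consist of each atomic formula over $A$ or its negation. Assume that the restriction of $p$ to any $k$ elements of $A$ is consistent. Then there are $C\subseteq A$ of size at most $k$, and the EM-type $\Phi$ of a $C$-indiscernible sequence, such that in every infinite sequence of type $\Phi$ all but finitely many terms realise $p$.
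\end{thm}

So the types over finite sets are controlled by finitely many kinds of indiscernible sequences. Most of the paper is spent showing that such a sequence is distal over finitely many coordinates, each lying in a strongly minimal set. The outcome is the following.

\begin{thm}\label{th_summary}
Let $M$ be finitely homogeneous and NIP, with theory $T$.

$\oplus_0$ $M$ is finitely bounded: for some $k$, a finite structure embeds in $M$ as soon as all its substructures of size at most $k$ do.

$\oplus_1$ $T$ is quasi-finitely axiomatisable. More precisely, there are finitely many definable families of strongly minimal sets in $M^{\eq}$ such that $T$ is axiomatised by one sentence and the schemes saying that the members of those families are infinite.

$\oplus_2$ $T$ is finitely axiomatisable if and only if it is distal, if and only if no strongly minimal set is definable with parameters in $M^{\eq}$.
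\end{thm}

\begin{cor}
Up to isomorphism and renaming of symbols, there are only countably many finitely homogeneous NIP structures, and each has a decidable theory.
\end{cor}

For stable $M$, those results are due to Lachlan \cite{Lachlan}, Cherlin, Harrington and Lachlan \cite{CHL} and Hrushovski \cite{Hru}. Simon \cite{rank1} classified the primitive structures of rank one and proved that distality implies finite axiomatisability. Onshuus and Simon \cite{OS} obtained distal expansions and countability for rosy $M$. Those classification results rest on a finite rank which drops under forking. No such rank exists in the presence of trees, and we do not use one. We leave parts (1) and (2) of the conjecture open.

Theorem \ref{th_local} is deduced in Section \ref{sec_types} from Simon's decomposition theorem for types \cite{decomp}. Uniformity comes from the $(p,q)$-theorem, as in the work of Chernikov and Simon \cite{ExtDef2}. Section \ref{sec_sm} is independent of Section \ref{sec_types} and constructs the strongly minimal sets. It starts from the idea of \cite[Lemma 2.6]{invdp}: a tuple which breaks as many indiscernible sequences as possible cannot break another one. It also borrows from domination in indiscernible sequences \cite{distal}, from Hyttinen's construction of types of weight one \cite{Hyt} and from Goode's treatment of triviality \cite{Goode}. The two are combined in Section \ref{sec_axioms}.

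\section{Setting and basic facts}

Throughout, $M$ is finitely homogeneous and NIP, $T$ is its theory and $\monster$ is a monster model. All atomic formulas have arity at most $r$, where $r\geq 2$. Tuples are finite and real. Sets of parameters may contain imaginaries, and $\acl$ is taken in $\monster^{\eq}$. We refer to \cite{NIPbook} for background.

The theory $T$ is $\omega$-categorical and eliminates quantifiers. Hence every $\Aut(\monster)$-invariant subset of $\monster^n$ is definable, and the algebraic closure of a finite set meets each sort in a finite set. Also, $T$ is axiomatised by its universal part and the \emph{extension axioms}. The $k$-th of those says that every quantifier-free $1$-type over at most $k$ elements which is consistent with $T$ is realised. We view models of the universal part as subsets of $\monster$. By the Sauer--Shelah lemma, the number of types over a finite set is polynomially bounded, so every tuple has finite dp-rank.

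Recall that $T$ is \emph{distal} if, whenever $I_0+(c)+I_1$ is indiscernible, with $I_0$ and $I_1$ dense without endpoints, and $I_0+I_1$ is indiscernible over a tuple $u$, then so is $I_0+(c)+I_1$.

\begin{fait}[Finite-co-finite theorem, {\cite[Section 3]{distal}}]\label{fact_fcf}
Let $I_1+I_2+I_3$ be indiscernible, with $I_1$ and $I_3$ infinite. If $I_1+I_3$ is indiscernible over $A$, then every formula over $A$ holds on a finite or cofinite subset of $I_2$.
\end{fait}

\begin{fait}\label{fact_comb}
For every $v$ there are $m,n,K$ such that every non-empty finite family of sets of VC-dimension at most $v$ has the following properties.

(i) \cite{pq} If any $m$ members have a common point, then some set of $n$ points meets every member.

(ii) \cite{CCT} Some member is determined, within the family, by its trace on a set of at most $K$ points.
\end{fait}

\subsection{Essential positions}

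An \emph{array} over $B$ is a finite family of sequences of tuples, called \emph{rows}, which are mutually indiscernible over $B$. Each row is indexed by a dense subset of an open interval of $\R$. The array is \emph{full} if the index sets are whole intervals. A \emph{position} is an index in one of the rows, and $\A_G$ denotes the entries of the array $\A$ at the positions in $G$. By Ramsey's theorem and compactness, imaginaries in $B$ can be replaced by real representatives over which $\A$ is still an array.

\begin{defi}
A position $p$ is \emph{essential} for the tuple $u$ if some formula $\phi(x)$, with parameters in $Bu$ and in entries at positions other than $p$, is true of the entry at $p$ and false of entries at positions arbitrarily close to $p$.
\end{defi}

The next lemma is a form of shrinking of indiscernibles \cite{BB}. We need the bound to be independent of the base and of the array.

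\begin{lemme}\label{lem_ess}
(i) A tuple $u$ has at most $e(|u|)$ essential positions, where the function $e$ depends only on $T$.

(ii) In a full array, disjoint open intervals containing no essential position for $u$ are mutually indiscernible over $Bu$ and all the remaining entries.
\end{lemme}
\begin{proof}
(i) We may assume that $B$ is real. Each essential position $p$ is then witnessed by an atomic formula or its negation, say $\phi_p$. It involves a set $G_p\ni p$ of at most $r$ positions. If there are many essential positions, the sunflower lemma gives $m$ of them for which the $G_p$ form a sunflower whose kernel contains none of these $m$ positions. Surround the positions in the petals by small disjoint intervals.

For each of the $m$ positions $p$, form an increasing sequence of tuples of entries. Each tuple takes two entries from the interval around $p$ and one from each other interval of the petal. Using the witness, we arrange that $\phi_p$ distinguishes the two entries in one tuple. By finite alternation, we arrange that it does not in the others. These $m$ sequences are mutually indiscernible over $B$ and the kernel, and none stays indiscernible after adding $u$. So $m$ is at most the dp-rank of $u$.

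(ii) The truth value of a formula is locally constant as one argument moves through non-essential positions. The statement follows by moving one argument at a time, since real intervals are connected.
\end{proof}

In particular, let $I$ be an indiscernible sequence indexed by $\R$ and let $W$ be finite. Then a final segment of $I$ is indiscernible over $W$. If finitely many sequences are mutually indiscernible over $IW$, then a final segment of $I$ is indiscernible over $W$ and those sequences. Indeed, we may take $W$ real, and then only $r$ entries of each sequence matter.

\begin{lemme}\label{lem_calib}
Let $\A$ be a full array over a finite real set $B$. Let $G$ be a finite set of positions, cutting the rows into intervals $V_1,\ldots,V_h$. Let $u$ be a tuple from $\A_G$ and let $X\subset\dcl(B\A_G)$ be finite. There is a finite set $F$ of rational positions with the following property. Given any finite number of tuples $u_j\equiv_{X\A_F}u$, there are open intervals $U_k\subseteq V_k$ such that every $u_j$ has the type of $u$ over $X\A_{U_1}\ldots\A_{U_h}$.
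\end{lemme}
\begin{proof}
Consider a tuple $u'$ of length $|u|$ and intervals $L_k<R_k$ in $V_k$ containing no essential position for $u'$. The joint type of $u'$, $B\A_G$ and these $2h$ intervals is determined by $r$ entries from each interval. So up to reindexing it has finitely many possible values. Hence there is $\ell$, independent of $u'$ and of the intervals, such that if $u'\equiv u$ over $X$ and $\ell$ entries of each interval, then $u'\equiv u$ over $X$ and all their entries.

Choose a bounded central interval in each $V_k$. Let $F$ contain $(e(|u|)+1)(\ell+1)$ rational positions of $V_k$ on each side of it. Given the $u_j$, let $U_k$ be a subinterval of the central interval containing no essential position for any $u_j$.

Fix $j$. By the choice of $F$, there are intervals $L_k<U_k<R_k$ in $V_k$ such that $u_j\equiv u$ over $X$ and all the $L_k$ and $R_k$. We replace $L_k+R_k$ by $U_k$, one $k$ at a time. At step $k$, both $L_k+R_k$ and $U_k$ are indiscernible over the set consisting of $Xu_j$, the $U_l$ for $l<k$, and the $L_l,R_l$ for $l>k$. They have the same EM-type over it. To see this, group consecutive entries into blocks and apply Fact \ref{fact_fcf}, taking for $I_2$ a final part of $L_k$ followed by $U_k$. So the replacement preserves $u_j\equiv u$.
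\end{proof}

\section{Types over finite sets}\label{sec_types}

Let $\pi(x)$ be a partial type over $\monster$, closed under consequences. It is \emph{generically stable over $A$} if two conditions hold. First, for each $\phi(x;y)$, the set of $b$ with $\phi(x;b)\in\pi$ is a union of $A$-definable sets. Second, whenever $a_i\models\pi|_{Aa_{<i}}$ for $i<\omega$, each formula of $\pi$ holds of almost all $a_i$.

The main theorem of \cite{decomp} says that in an NIP theory every type is compressible relative to a generically stable partial type. By compactness it takes the following explicit form.

\begin{fait}[\cite{decomp}]\label{fact_decomp}
Let $p\in S_x(A)$. There is $\pi(x)$, generically stable over $A$, with $\pi|_A\subseteq p$, such that the following holds. For every $\phi(x;y)$ there are $\zeta(x;z)\in L$ and $\psi(x;w)\in L(A)$, with all instances of $\psi$ in $\pi$, such that for each finite $A_0\subseteq A$ there is $e\in A^{|z|}$ with $\zeta(x;e)\in p$ and
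\[\{\zeta(x;e)\}\cup\{\psi(x;d):d\in\monster^{|w|}\}\vdash p_\phi|_{A_0}.\]
\end{fait}

Call a partial type over $\monster$ a \emph{limit} if there is a sequence $(a_i)_{i<\omega}$ such that each of its formulas holds of almost all $a_i$. In Fact \ref{fact_decomp}, the set $p\cup\pi$ is consistent. It is a limit, as we see by choosing $a_i\models p\cup\pi|_{Aa_{<i}}$.

\begin{proof}[Proof of Theorem \ref{th_local}]
Suppose that for each $k$ there is a counterexample $(A_k,p_k)$. Name $A_k$ by a predicate, code $p_k$ by finitely many relations on $A_k$, and take a non-principal ultraproduct $(M^*,A,p)$, with $M^*\prec\monster$. The set $p$ is finitely consistent, so it determines a complete type over $A$.

Apply Fact \ref{fact_decomp} to the finitely many atomic formulas and take conjunctions. We obtain a quantifier-free formula $\zeta(x;z)$ and a formula $\psi(x;w,b)$, with $b$ a tuple from $A$. Let $\Psi_b$ be the set of all instances of $\psi(x;w,b)$.

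For a literal $\delta(x;y)$, the relation $\{\zeta(x;e)\}\cup\Psi_b\vdash\delta(x;d)$ between $d$, $e$ and $b$ is invariant, hence definable. So the sets of tuples $e$ that it defines, as $\delta$, $d$ and $b$ vary, form a family of finite VC-dimension. Let $m$ and $n$ be given by Fact \ref{fact_comb}(i). Let $Z$ be the set of $e$ from $A$ with $\zeta(x;e)\in p$. Then:

\smallskip
$\bullet_0$ any $m$ literals of $p$ are implied by $\{\zeta(x;e)\}\cup\Psi_b$ for a single $e\in Z$;

$\bullet_1$ for all $e_1,\ldots,e_n\in Z$, the set $\{\zeta(x;e_j):j\leq n\}\cup\Psi_b$ is a limit.

\smallskip\noindent
Being a limit is an invariant, hence definable, condition on $(e_1,\ldots,e_n,b)$. So both statements are first order. They therefore hold in $(M,A_k,p_k)$, for some $b$ from $A_k$, for arbitrarily large $k$.

For such a $k$, Fact \ref{fact_comb}(i) gives $e_1,\ldots,e_n\in Z$ such that $\Sigma=\{\zeta(x;e_j):j\leq n\}\cup\Psi_b$ implies $p_k$. Let $C$ be the set of elements of $b,e_1,\ldots,e_n$. Its size is bounded independently of $k$. Take a sequence witnessing that $\Sigma$ is a limit. As the language is finite, it has a $C$-indiscernible subsequence, of EM-type $\Phi$ say. Since $\Sigma$ is invariant over $C$, almost all terms of any sequence of type $\Phi$ realise the finite set $p_k$. For large $k$ this is a contradiction.
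\end{proof}

In particular the set $p$ in Theorem \ref{th_local} is consistent. Adding one point at a time, we obtain $\oplus_0$.

\begin{cor}\label{cor_acl}
For every sort of $\monster^{\eq}$ there is $k$ such that if $d$ is in that sort, $A$ is real and $d\in\acl(A)$, then $d\in\acl(C)$ for some $C\subseteq A$ of size at most $k$.
\end{cor}
\begin{proof}
We may assume that $A$ is finite. Write $d=g(b)$, with $b$ a tuple and $g$ definable over $\emptyset$. Apply Theorem \ref{th_local} to $\tp(b/A)$, and let $(b_i)_{i<\omega}$ have type $\Phi$. Let $O$ be the finite orbit of $d$ over $A$. Then $g(b_i)$ takes some value $d'\in O$ infinitely often. The same is true of every conjugate of the sequence over $C$, so all conjugates of $d'$ over $C$ lie in $O$. Hence $d'\in\acl(C)$, and so $d\in\acl(C)$.
\end{proof}

\section{Strongly minimal sets}\label{sec_sm}

In this section we fix a finite set $B_0$, a $B_0$-indiscernible sequence $I=(c_i)_{i\in\R}$ and a $B_0$-definable function $f$ with values in $\monster^{\eq}$. We work over $B_0$ and omit it from the notation. The element $f(c_i)$ records the part of $c_i$ which has already been accounted for. On a first reading, one can take $f$ to be constant.

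For a sequence $J=(b_i)_{i\in\R}$, put
\[J^0=\{b_q:q\in\Q\}\cup\{f(b_i):i\in\R\}.\]
Call $J$ a \emph{test sequence} over $X$ if, over each finite subset of $X$, it is indiscernible with the same EM-type as some final segment of $I$. Test sequences exist, and their type over $X$ is unique.

\begin{defi}
We write $X\leq Y$ if $\tp(b_i/YJ^0)\vdash\tp(b_i/XJ^0)$, where $J$ is a test sequence over $XY$ and $i$ is irrational.
\end{defi}

This does not depend on $J$ or $i$. The relation $\leq$ is transitive, holds when $X\subseteq\dcl(Y)$, and can be checked on finite subsets of $X$. It is preserved by automorphisms fixing a final segment of $I$. It is also unchanged if we replace $I$ by a final segment. When we do so, we reindex by $\R$, sending rationals onto rationals.

\begin{rem}\label{rem_inI}
Assume that $I$ is indiscernible over $XY$ and that $X\not\leq Y$. Then $X\not\leq YI$. Also, for each irrational $i<0$, there is $c'\equiv c_i$ over $YI^0I_{>0}$ with $c'\not\equiv c_i$ over $XI^0$.

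Indeed, $X\not\leq Y$ says that some formula over $XJ^0$ is false of $b_i$ and consistent with $\tp(b_i/YJ^0)$. Finitely many entries lying to the left or to the right of its parameters can be moved to rational positions. Both statements then follow by compactness, the first with $J$ a test sequence over $XYI$ and the second with $J=I$.
\end{rem}

The rest of the section proves the following theorem.

\begin{thm}\label{th_sm}
Assume that $Iu\not\leq I$ for some tuple $u$. Then there are a finite set $B^+\supseteq B_0$, an open interval $U$ such that $I_U$ is indiscernible over $B^+$, and a $B^+$-definable strongly minimal set $D$, such that for some irrational $i\in U$ and some $d\in D$,
\[d\in\acl(B^+c_i)\setminus\acl(B^+I_{U\cap\Q}f(c_i)).\]
\end{thm}

\subsection{Domination}

\begin{lemme}\label{lem_weight}
Let $w$ be a tuple. Assume that $u_1,\ldots,u_m$ are finite sets with $u_k\not\leq Xu_{<k}$ and $u_k\leq Xw$ for all $k$. Then $m\leq e(|w|)$.
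\end{lemme}
\begin{proof}
Let $J$ be a test sequence over all of these. We find distinct irrationals $i_k$ and tuples $v_k$ such that
\[v_1\ldots v_m\equiv_{XJ^0}b_{i_1}\ldots b_{i_m}\quad\text{and}\quad v_k\not\equiv_{u_kJ^0}b_{i_k}\text{ for all }k.\]
Given $v_{<k}$, choose a new irrational $i_k$ which is not essential for $v_{<k}$ in $J$ over $X$. Moving $i_k$ to nearby rationals shows that $v_{<k}b_{i_k}\equiv_{XJ^0}b_{i_1}\ldots b_{i_k}$. By hypothesis, there is an automorphism $\sigma$ fixing $Xu_{<k}J^0$ such that $v_k:=\sigma(b_{i_k})\not\equiv_{u_kJ^0}b_{i_k}$. Replace $v_{<k}$ by $\sigma(v_{<k})$. This completes the induction.

Since $u_k\leq Xw$, we have $v_k\not\equiv_{XwJ^0}b_{i_k}$. Let $\tau$ fix $XJ^0$ and send each $v_k$ to $b_{i_k}$. Then $\tau(w)$ and $w$ have the same type over $XJ^0$, but different types over $XJ^0b_{i_k}$. Comparing $i_k$ with nearby rationals shows that each $i_k$ is essential for $\tau(w)$. Now apply Lemma \ref{lem_ess}.
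\end{proof}

A \emph{frame} is an array over a base which contains a final segment of $I$. We identify a frame with the union of its base and its entries. Let $\lambda$ be the length of the tuple $u$ in Theorem \ref{th_sm}. Let $n$ be maximal such that some $\lambda$-tuple $z$ has $n$ essential positions in some frame $X$ with $Xz\not\leq X$. It exists by the hypothesis of the theorem and Lemma \ref{lem_ess}. Thus:

\smallskip
$(*)$\quad If a $\lambda$-tuple $u$ has more than $n$ essential positions in a frame $X$, then $Xu\leq X$.

\begin{lemme}\label{lem_spread}
Let $\A$ be a frame over $B$ with all rows indexed by $\R$, and write $\A_t$ for the entries of index $t$. Let $u$ be a $\lambda$-tuple whose essential positions all have index $0$. Then there are $u_t$, $t\in\R$, with $u_0=u$, such that $(\A_t,u_t)_{t\in\R}$ is indiscernible over $B$ and the following hold.

(i) For finite $S\subset\R$, the essential positions of $u_S=(u_t)_{t\in S}$ have their indices in $S$.

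(ii) Assume that $B'\subseteq B$ contains a final segment of $I$ and that $u$ has more than $n$ essential positions in $\A$ over $B'$. If $B'\A_{\neq s}\subseteq X\subseteq B'\A$, then $Xu_{\neq s}\leq X$.
\end{lemme}
\begin{proof}
Let $\sigma_t$ fix $B$ and translate all rows by $t$. Take an indiscernible sequence realising the EM-type of $(\A_t,\sigma_t(u))_t$ over $B$. By Lemma \ref{lem_ess}(ii), we can conjugate it over $B$ to have the required form.

The set of indices of the essential positions of $u_S$ is finite and invariant under order automorphisms fixing $S$. This gives (i).

For (ii), it suffices to show that $Xu_Su_t\leq Xu_S$ when $S$ is finite and $s\notin S\cup\{t\}$, with $t\notin S$. Let $X_0\subseteq Xu_S$ be finite and contain witnesses for $n+1$ essential positions of $u_t$. Such witnesses can be chosen to avoid the index $s$. By (i), the rows restricted to a small interval around $t$ form a frame over $B'\cup(X_0\setminus\A_t)$. This frame is contained in $Xu_S$, so $X_0u_t\leq Xu_S$ by $(*)$.
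\end{proof}

\subsection{A sequence of weight one}

Take $X$ and $z$ as in the definition of $n$. Choose a finite $X_0\subseteq X$ such that $X_0z\not\leq X$ and $X_0$ contains witnesses for the $n$ essential positions. Keep $n$ rows, each a small interval around one of those positions and containing no other entry of $X_0$. Let $B$ be the part of $X_0$ outside these rows. Extend the rows to full ones, and shrink them so that $z$ has no other essential position. Index them by $\R$, with the essential positions at $0$. Write $a_s$ for the tuple of entries of index $s$, and $a$ for the whole array.

Every finite part of $a$ is conjugate, over $Ba_0z$ and a final segment of $I$, to a part of the old rows. So by compactness $Ba_0z\not\leq Ba$. Replace $I$ by a final segment which is indiscernible over $Baz$.

By Remark \ref{rem_inI}, we have $Ba_0z\not\leq BaI$. The same remark gives $i<0$ and $z^*\equiv z$ over $BaI^0I_{>0}$ such that $z^*\not\equiv z$ over $Ba_0I^0c_i$. So $i$ is essential for $z^*$ in $I$. Add to $B$ the elements of $I^0$, other than $f(c_i)$, used in a witness.

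Take a small interval $U$ around $i$ and shrink the rows of $a$. Then $a$ and $I_U$ form a frame over $BI_{>0}$ in which $z^*$ has exactly one essential position in each of the $n+1$ rows. Moving the other positions of $U$ to rationals, we see that $z^*\equiv z$ over $X^*=BaI_{U\setminus\{i\}}I_{>0}$. Hence $Ba_0z^*\not\leq X^*$.

Apply Lemma \ref{lem_spread} to $z^*$, and then forget the row $I_U$. We obtain tuples $z_s$. Put $y_s=(a_s,z_s)$, and replace $I$ by a final segment of $I_{>0}$ which is indiscernible over $B$ and all the $y_s$. We now have:

\smallskip
$\bullet_0$ $I$ and $y=(y_s)_{s\in\R}$ are mutually indiscernible over $B$;

$\bullet_1$ for finite $S$, the rows of $a$, cut at $S$, are mutually indiscernible over $BIy_S$;

$\bullet_2$ $z_s$ has $n$ essential positions in the rows of $a$ over $B$, all of index $s$;

$\bullet_3$ $By_s\not\leq BIaz_{\neq s}$.

\smallskip\noindent
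The last point follows from Lemma \ref{lem_spread}(ii) and the transitivity of $\leq$.

Set
\[E=B\cup I^0\cup I_{>0}\cup a\cup\{z_q:q\in\Q\}.\]
For irrational $s$, let $P_s$ be the set of realisations of $\tp(z_s/E)$. For $u\in P_s$, write $\hat u=Ba_su$. Let $S$ be a finite set of irrationals. A tuple $(u_s)_{s\in S}$ with $u_s\in P_s$ is \emph{independent} if it has the type of $z_S$ over $E$, and \emph{dependent} otherwise. When we speak of independence, the positions are always understood to be distinct. By $\bullet_3$, an independent tuple satisfies $\hat u_s\not\leq Eu_{\neq s}$ for all $s\in S$.

\begin{lemme}\label{lem_dead}
Let $u\in P_s$. Let $w$ be either $z_S$, with $S$ a finite set of irrationals not containing $s$, or $c_i$, with $i<0$ irrational. If $u\not\equiv_{Ew}z_s$, then $Ewu\leq Ew$.

Moreover, when $w=z_S$ there is a finite $X_0\subseteq Ew$ with the following property. We have $Xu\leq X$ whenever $X_0I_{>0}\subseteq X\subseteq Ew$ and $X$ contains $a_t$ for all $t$ near $s$ and $y_q$ for all rational $q$ near $S$.
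\end{lemme}
\begin{proof}
Let $w=z_S$. Take $S'\subseteq S$ minimal such that $u\not\equiv z_s$ over $Ez_{S'}$, and take $p\in S'$. Let $X_0$ contain $Ba_sy_S$ and the parameters of a formula witnessing this. The formula takes the same value for $u$ and $z_s$ when $y_p$ is replaced by $y_q$, for $q$ rational and near $p$. So $p$ is essential for $u$ in the row $y$.

Given a finite $X_1$ with $X_0\subseteq X_1\subseteq X$, take the rows of $a$ near $s$, and the row $y$ near $p$ restricted to $\Q\cup\{p\}$. By $\bullet_0$ and $\bullet_1$, they form a frame over $I_{>0}$ and the rest of $X_1$. This frame is contained in $X$, and $u$ has $n+1$ essential positions in it by $\bullet_2$. So $X_1u\leq X$ by $(*)$.

For $w=c_i$, use the row $I$ near $i$ in place of $y$ near $p$.
\end{proof}

\begin{lemme}[Weight one]\label{lem_one}
If $\bar u_0\bar u_1\bar u_2$ and $u\bar u_0$ are independent, then one of $u\bar u_0\bar u_1$ and $u\bar u_0\bar u_2$ is independent.
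\end{lemme}
\begin{proof}
We may assume that $\bar u_k=z_{S_k}$. Let $u\in P_s$, and suppose that both tuples are dependent. Take $S_1$ minimal, and let $p\in S_1$. Let $X_1\subseteq Ez_{S_0}z_{S_1}$ be finite with $u\not\equiv_{X_1}z_s$. Let $X_0$ be given by Lemma \ref{lem_dead} for $S_0\cup S_2$.

Let $B_1$ consist of $BI^0I_{>0}$, the $y_q$ for rational $q$ in a small neighbourhood of $S_0\cup S_2$, and the entries in $X_0X_1$ other than $a_s$, $a_p$ and $z_p$. Let $B'$ be obtained from $B_1$ by omitting $z_{S_2}$.

For small intervals $U\ni s$ and $V\ni p$, the rows of $a_U$ and the row $y_V$ form a frame $\A$ over $B_1$. The essential positions of $u$ in it are the $n+1$ positions at $s$ and $p$, and they are already essential over $B'$. Put $X=B'a_Ua_V$. Then:

\smallskip
$\cdot$ $\hat u\leq Xz_{S_2}$, by Lemma \ref{lem_dead};

$\cdot$ $\hat u\not\leq Xz_{V\setminus\{p\}}$.

\smallskip\noindent
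For the second point, note that $u\equiv z_s$ over $Xz_{V\setminus\{p\}}$. This follows from the minimality of $S_1$, after moving the positions of $V\setminus\{p\}$ to rationals. Then use $\bullet_3$.

Reindex $U$ and $V$ by $\R$, with $s$ and $p$ at $0$, and apply Lemma \ref{lem_spread} over $B_1$. Let $\hat u_t$ be the translate of $\hat u$ corresponding to $u_t$. Translations fix $B_1$ and preserve $X$, so $\hat u_t\leq Xz_{S_2}$ for all $t$. By the second point and Lemma \ref{lem_spread}(ii), we have $\hat u_t\not\leq Xu_{\neq t}$. Since $\hat u_t\subseteq Xu_t$, this contradicts Lemma \ref{lem_weight}.
\end{proof}

\subsection{Triviality}

A \emph{circuit} is a minimal dependent tuple. Order automorphisms of $\R$ preserving $\Q$ act on $y$, and so induce automorphisms of $\monster$ which preserve $E$ and independence. They are transitive on increasing tuples of irrationals of a given length.

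\begin{lemme}\label{lem_trivial}
Circuits exist, and they all have size $2$.
\end{lemme}
\begin{proof}
Fix an irrational $i<0$. By $\bullet_3$ and Remark \ref{rem_inI}, for each irrational $s$ there is $u_s\in P_s$ with $u_s\not\equiv_{Ec_i}z_s$. Then $\hat u_s\leq Ec_i$ by Lemma \ref{lem_dead}. By Lemma \ref{lem_weight}, a long enough tuple of such $u_s$ is dependent. So circuits exist.

If $(u,z_S)$ is a circuit, then every position in $S$ is essential for $u$ in the array $(I,y)$. So the size of circuits is bounded. Let $k$ be the maximal size, suppose that $k\geq3$, and let $w\bar u$ be a circuit of size $k$. We use the following case of Lemma \ref{lem_one}:

\smallskip
$(**)$\quad If $v\bar u_0$ and $v'\bar u_0\bar u_1$ are independent and $vv'\bar u_0$ is dependent, then $v\bar u_0\bar u_1$ is independent.

\smallskip
Take a copy of the circuit which keeps the position of $w$, and whose other positions are new and not essential for $w\bar u$. Its subtuples of size $k-1$ are independent. So we can conjugate it over $E$ to have the form $wz_Sw'$, with $|S|=k-2$. Moving $S$ to nearby rationals shows that every independent subtuple of $w\bar u$ stays independent when $z_S$ is added.

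By $(**)$ over $z_S$, the tuple $w'\bar uz_S$ is dependent, and it becomes independent if we remove any one element of $\bar u$. It is also independent if we remove $w'$. So it contains a circuit containing $w'\bar u$. By maximality of $k$, the tuple $w'\bar u$ is a circuit.

Write $\bar u=u\bar u^-$, pick $t\in S$ and let $S'=S\setminus\{t\}$. The tuples $w'wz_{S'}$ and $z_twz_{S'}\bar u^-$ are independent, while $w'z_twz_{S'}$ is dependent. By $(**)$, the tuple $ww'\bar u^-$ is independent. But $u\bar u^-$ is independent, and both $u\bar u^-w$ and $u\bar u^-w'$ are dependent. This contradicts Lemma \ref{lem_one}.
\end{proof}

Write $u\sim v$ if the pair $uv$ is dependent. We have shown that a tuple is independent as soon as its pairs are. By Lemma \ref{lem_one}, the relation $\sim$ is transitive on elements at three distinct positions. Each $u\in P_s$ has a partner $v\sim u$ in every $P_t$ with $t\neq s$.

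\subsection{Definability}

\begin{lemme}\label{lem_reldef}
For $s\neq t$, the relation $\sim$ is relatively definable on $P_s\times P_t$.
\end{lemme}
\begin{proof}
Apply Lemma \ref{lem_calib} to the array $\A=(I,y)$, over real representatives of $B$, and to the tuple $z_sz_t$. Take for $G$ the positions $s,t$ in $y$ and $0$ in $I$, and take $X=Bc_0a_sa_t$. We obtain $F$, with $X\A_F\subseteq E$. We show that if $uv\in P_s\times P_t$ has the type of $z_sz_t$ over $X\A_F$, then it is independent.

Suppose that $u\sim v$. Let $U_k$ be the intervals given by Lemma \ref{lem_calib}, and let $E'$ consist of $X$ and the part of $E$ indexed by the $U_k$. Then $uv\equiv_{E'}z_sz_t$. Order isomorphisms $V_k\to U_k$ preserving $\Q$ induce an automorphism carrying $E$ onto $E'$. So everything proved about independence over $E$ also holds over $E'$.

Choose distinct irrationals $s',t'$ in one of the $U_k$ in the row $y$. There is $u'\in P_{s'}$ such that $uu'$ is already dependent over $E'$. Indeed, dependence is witnessed by finitely many parameters, and these can be moved into $E'$ by order automorphisms preserving $\Q$ and fixing $s$, $s'$ and the position $0$ of $I$. Choose $v'\in P_{t'}$ in the same way for $v$. By transitivity over $E$ and over $E'$, the pair $u'v'$ is dependent over $E$ and independent over $E'$.

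Let $\phi(a_{s'}u',a_{t'}v';g)$ hold while $\phi(y_{s'},y_{t'};g)$ fails. Here $g$ is a finite part of $E$ not involving the positions $s'$ and $t'$. Fix a large $m$. Choose distinct irrationals $s_1,\ldots,s_m$ near $s'$ and $t_1,\ldots,t_m$ near $t'$. Move $u'v'$ to a pair $u_jv_j\in P_{s_j}\times P_{t_j}$ by an automorphism which preserves $E$ and $E'$ and fixes $g$. Conjugating over $E$, we may assume that $u_j=z_{s_j}$.

By transitivity, elements of different pairs are independent over $E$. So all pairs from $u_1v_1\ldots u_mv_m$ are independent over $E'$, and hence the whole tuple is. Take an automorphism over $E'$ sending it to $z_{s_1}z_{t_1}\ldots z_{s_m}z_{t_m}$, and let $g'$ be the image of $g$. Then $\phi(y_{s_j},y_{t_j};g')$ holds for all $j$. On the other hand, $\phi(y_q,y_{q'};g')$ fails for rationals $q$ near $s'$ and $q'$ near $t'$. So for each $j$, one of $s_j$ and $t_j$ is essential for a real representative of $g'$. For large $m$ this contradicts Lemma \ref{lem_ess}.
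\end{proof}

\begin{proof}[Proof of Theorem \ref{th_sm}]
Fix an irrational $s$. For $u,u'\in P_s$, write $u\approx u'$ if they have a common partner at some other position. By transitivity through a third position, they then have the same partners at every position other than $s$. So $\approx$ is an equivalence relation. By Lemma \ref{lem_reldef}, both $\approx$ and its complement are type-definable. By compactness, $\approx$ is the restriction to $P_s$ of an $E$-definable equivalence relation $\epsilon$.

\smallskip\noindent
\underline{Claim 1}: The set $P_s/\epsilon$ is infinite, and all its $m$-tuples of distinct elements have the same type over $E$.

Proof: Fix distinct irrationals $t_1,\ldots,t_m$, different from $s$. Each $z_{t_j}$ determines the class of its partners in $P_s$, and these classes are distinct. Conversely, given $m$ distinct classes, choose partners for them in $P_{t_1},\ldots,P_{t_m}$. These are pairwise independent, hence conjugate over $E$ to $z_{t_1},\ldots,z_{t_m}$. This proves the claim.

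\smallskip
Let $G$ contain $s$, the position $0$ of $I$, and the positions of the parameters of $\epsilon$. Let $X$ consist of $B$ and the part of $E$ at those positions. Apply Lemma \ref{lem_calib} to $\A=(I,y)$ and $z_s$, obtaining $F$. Let $Z$ be the definable set of realisations of $\tp(z_s/X\A_F)$, and let $D=Z/\epsilon$.

Any finite subset of $Z$ can be moved into $P_s$ by an automorphism fixing $X$: use the automorphism induced by order isomorphisms $U_k\to V_k$. By Claim 1, $D$ is an infinite indiscernible set over $X$. By NIP, it is strongly minimal.

Choose an irrational $i<0$ outside $G$. As in Lemma \ref{lem_trivial}, take $u\in P_s$ with $u\not\equiv_{Ec_i}z_s$. Let $d\in D$ be its class. By Claim 1, $d\notin\acl(E)$.

\smallskip\noindent
\underline{Claim 2}: We have $d\in\acl(Ec_i)$.

Proof: Otherwise there are arbitrarily many conjugates $u_1,\ldots,u_m$ of $u$ over $Ec_i$ in distinct classes. Choose partners $v_j\sim u_j$ at distinct positions. The $v_j$ form an independent tuple. Two applications of Lemma \ref{lem_dead} give $\hat v_j\leq Eu_j\leq Ec_i$. This contradicts Lemma \ref{lem_weight}.

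\smallskip
Finally, choose a finite $B^+\subseteq E$ containing $X\A_F$ and not involving the position $i$, such that $d\in\acl(B^+c_i)$. Let $U$ be a small interval around $i$. Then $I_U$ is indiscernible over $B^+$ by $\bullet_0$, and $B^+I_{U\cap\Q}f(c_i)\subseteq E$.
\end{proof}

\section{Axiomatisability}\label{sec_axioms}

\subsection{Axioms of infinity}

We say that $N\subseteq\monster$ \emph{represents} an imaginary if it is the class of a tuple from $N$.

\begin{lemme}\label{lem_long}
Let $C\subset\monster$ be finite and let $\Phi$ be the EM-type of a $C$-indiscernible sequence of elements. There are a finite real set $B\supseteq C$, finitely many $B$-definable strongly minimal sets $D_1,\ldots,D_h$ and an integer $K$ with the following property. Assume that $N\supseteq B$ satisfies the $K$-th extension axiom and represents infinitely many elements of each $D_l$. Then $N$ contains arbitrarily long finite sequences of type $\Phi$.

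If $T$ is distal, we can take $h=0$.
\end{lemme}
\begin{proof}
Group a sequence of type $\Phi$ into blocks of $r$ consecutive elements, forming a sequence $I=(c_i)_{i\in\R}$. Consider a finite real $B\supseteq C$ over which some interval of $I$ is indiscernible, and a finite union $D$ of $B$-definable strongly minimal sets. Restrict $I$ to that interval. Let $f(c)$ be the code of the finite set $\acl(Bc)\cap D$.

The sequence $(f(c_i))$ lies in a set of finite Morley rank. Let $\mathfrak s$ be its global average type and $\rho$ the Morley rank of $\mathfrak s$. We use the standard facts that Morley rank here is algebraic dimension, and that $\mathfrak s$ is the only extension of rank $\rho$ of its restriction to $B$ and any infinite part of the sequence. Also, $f(c_i)$ realises $\mathfrak s$ over any finite set over which an interval around $i$ is indiscernible.

The set $\acl(Bc_i)$ contains $\rho$ independent generic points of strongly minimal sets. These extend to $\rho$ mutually indiscernible sequences, none of which is indiscernible over $Bc_i$. So $\rho$ is bounded by the dp-rank of an $r$-tuple. Choose $B$, $D$ and the interval so that $\rho$ is maximal.

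Then $Iu\leq I$ for all $u$, where we work over $B_0=B$. Otherwise Theorem \ref{th_sm} gives a larger base and a new strongly minimal set, whose addition to $D$ increases $\rho$. Replacing that base by real representatives does not decrease $\rho$. If $T$ is distal, then $Iu\leq I$ already holds with $B=C$ and $D=\emptyset$, and we use that choice.

By Lemma \ref{lem_ess}, some infinite convex part of the underlying sequence of elements is indiscernible over $B$. As the blocks are indiscernible over $B$, so is the whole underlying sequence. Let $\Phi_B$ be its EM-type over $B$.

\smallskip\noindent
\underline{Claim}: There is $\ell$ with the following property. Let $L+(c)+R$ be a sequence of blocks of type $\Phi_B$, with $\ell$ blocks in each of $L$ and $R$. Let $u$ be an $r$-tuple such that $L+R$ is indiscernible over $Bu$ and $\dim(f(c)/BLRu)\geq\rho$. Then $c$ has the same type over $Bu$ as the blocks of $L$.

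Proof: Otherwise, compactness gives a counterexample with $L=I+(b_q)_{q<i}$ and $R=(b_q)_{q>i}$, where $q$ ranges over $\Q$ and $i$ is irrational. Complete $(b_q)$ to $J=(b_j)_{j\in\R}$ so that $I+J$ is indiscernible over $Bu$. Then $J$ is a test sequence over $BIu$.

Let $Y=BIJ_{\Q}u$. By the hypothesis on dimension, $f(c)\models\mathfrak s|_Y$. The family $\bar g=(f(b_j))$, for irrational $j\neq i$, is a Morley sequence of $\mathfrak s$ over $Yb_i$. Let $\bar g'$ be a Morley sequence of $\mathfrak s$ over $Yc$ with the same index set. Then
\[c\,\bar g'\equiv_{BIJ_{\Q}}b_i\,\bar g\quad\text{and}\quad f(c)\,\bar g'\equiv_Yf(b_i)\,\bar g.\]
An automorphism witnessing the second relation sends $c$ to some $c^*$ with $c^*\equiv_{BIJ^0}b_i$ and $c^*\not\equiv_{Bu}b_i$. This contradicts $Iu\leq I$ and proves the claim.

\smallskip
Let $N$ be as in the statement, with $K$ large. We build sequences $S+W$ of type $\Phi_B$ in $N$, with $|W|=2\ell r$ and $S$ arbitrarily long. The extension axiom gives one with $S$ empty.

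Given $S+W$, take $W'$ in $\monster$ of length $2\ell r+1$ which, when inserted in the middle of $W$, gives a sequence of type $\Phi_B$. Let $\bar d$ be a basis of $\acl(BW')\cap D$ over $BW$. Its length is bounded independently of $S$. Choose a tuple $\bar d'$ of elements represented in $N$, lying in the same strongly minimal sets as those of $\bar d$, and independent over $BSW$. This is possible because the algebraic closure of a finite set meets $D$ in a finite set.

Conjugating over $BW$, we may assume that $\bar d=\bar d'$. Now realise in $N$ the type of $W'$ over $BW$ and representatives of $\bar d'$. This involves a bounded number of elements, which determines $K$. So we may assume that $W'\subseteq N$.

For every increasing $r$-tuple $c$ from $W'$, we have
\[\dim(f(c)/BSW)=\dim(f(c)/BW)\geq\rho.\]
By the claim, $c$ has the type of an increasing $r$-tuple from $W$ over $B$ and any $r$ elements of $S$. By quantifier elimination, $S+W'$ has type $\Phi_B$. Move the first element of $W'$ to $S$ and continue.
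\end{proof}

\begin{proof}[Proof of $\oplus_1$]
Let $k$ be given by Theorem \ref{th_local} for $|x|=1$. Up to conjugacy, there are finitely many pairs $(C,\Phi)$ with $|C|\leq k$. Apply Lemma \ref{lem_long} to each of them. Let $T_0$ consist of the finitely many universal sentences given by $\oplus_0$, and one extension axiom. Take the latter large enough for all the integers $K$ and all the sets $B$ that occur.

Each $D_l$ is the quotient of a quantifier-free definable set by a quantifier-free definable equivalence relation. Add to $T_0$ the scheme saying that this quotient is infinite whenever the parameters have the quantifier-free type of $B$.

Let $N$ be a model of those axioms. By $\oplus_0$, we may assume that $N\subseteq\monster$. Let $A\subseteq N$ be finite and $p\in S_1(A)$, and take $(C,\Phi)$ from Theorem \ref{th_local}. By compactness, every long enough finite sequence of type $\Phi$ contains a realisation of $p$. The extension axiom gives a copy of $B$ over $C$ in $N$, and then Lemma \ref{lem_long} gives such a sequence in $N$. So $N$ satisfies all the extension axioms, and $N\models T$.
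\end{proof}

\subsection{The distal case}

If $T$ is distal, then no scheme of infinity occurs in the previous proof. So $T$ is finitely axiomatisable, as was shown in \cite{rank1}.

If $T$ is not distal, stretch a counterexample to the definition into a sequence $I+J$, indiscernible over $u$, with the offending tuple filling an irrational cut of $J_{\Q}$. This shows that $Iu\not\leq I$ with $f$ constant. So Theorem \ref{th_sm} gives a strongly minimal set.

The next lemma therefore completes the proof of $\oplus_2$. The use of Fact \ref{fact_comb}(ii) to build a model from isolated types follows \cite{BKS}.

\begin{lemme}
If a strongly minimal set $D$ is definable in $\monster^{\eq}$, then $T$ is not finitely axiomatisable.
\end{lemme}
\begin{proof}
Let $D$ be defined over the finite real set $B$, and fix $k$. It is enough to find $N\subseteq\monster$ which satisfies the $k$-th extension axiom and is not a model of $T$.

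View a type over a finite set as the set of atomic formulas that it contains. Fact \ref{fact_comb}(ii) then gives $K$ with the following property. For every finite $A$, every $1$-type over at most $k$ elements of $A$ has a realisation $z$ such that $\tp(z/C)\vdash\tp(z/A)$ for some $C\subseteq A$ with $|C|\leq K$.

Choose a finite $A_0\supseteq B$ such that $D_0=\acl(A_0)\cap D$ is very large compared with $K$. Starting from $A_0$, add such elements $z$ one at a time, so that the union $N$ satisfies the $k$-th extension axiom. We show that $\acl(A)\cap D=D_0$ at each stage $A$.

Assume this for $A$, and suppose that $\acl(Az)\cap D$ contains some $d\notin D_0$. By Corollary \ref{cor_acl}, we have $d\in\acl(C'z)$ for some $C'$ of bounded size with $BC\subseteq C'\subseteq A$. Let $\bar d$ be a basis of $\acl(C'z)\cap D$ over $C'$. By $\omega$-categoricity, its length is bounded. So is the number of elements of $D$ algebraic over $C'$ and any $|\bar d|$ elements of $D$. As $D_0$ is large, it contains a tuple $\bar d'$ of the same length as $\bar d$ which is independent over $C'$.

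An automorphism over $C'$ sending $\bar d$ to $\bar d'$ sends $z$ to some $z'$ with $\acl(C'z')\cap D\subseteq\acl(A)$. But $z'\equiv_Cz$, and so $z'\equiv_Az$. This gives $d\in\acl(A)$, a contradiction.

Thus $\acl(N)\cap D$ is finite. If $N$ were a model of $T$, it would be an elementary substructure of $\monster$ containing $B$. It would then represent infinitely many elements of $D$.
\end{proof}

\begin{problem}
Can the strongly minimal sets given by Lemma \ref{lem_long} be used to decide parts (1) and (2) of Simon's conjecture?
\end{problem}

\end{document}
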